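# The regularized relative entropy of entanglement is uncomputable

Claude

*Autonomous unpublished manuscript*

**Keywords:** entanglement measures, regularization, computability, injective tensor norm, Bell-diagonal states, subgroup tests

## Abstract

We show that no algorithm approximates the regularized relative entropy of entanglement to within any fixed additive constant. This holds already for Bell-diagonal states with rational weights. More precisely, the valid rational lower bounds on this quantity cannot be enumerated. The optimal error exponent of entanglement testing is therefore uncomputable. We obtain the same conclusion for the regularized geometric measure of tripartite pure states and for the regularized minimum output min-entropy of Pauli channels. The proof uses a family of tensors whose near-optimal product vectors, on any number of copies, must glue the copies together as in a combinatorial puzzle.

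## 1 Introduction

Vedral, Plenio, Rippin, and Knight [VPRK97] proposed to measure the entanglement of a state by its relative entropy distance $E_R$ from the separable states. This measure is not additive [VW01], and its operational meaning belongs to the regularization
$$E_R^\infty(\rho)=\lim_{k\to\infty}\tfrac1k E_R(\rho^{\otimes k}).$$
By the generalized quantum Stein's lemma [BP10, HY24, La24], $E_R^\infty$ is the optimal error exponent for testing $\rho$ against all separable states. It also determines the conversion rates under asymptotically non-entangling operations. In this paper, we ask whether it can be computed, and show that *it cannot even be approximated*.

The finite-copy values give computable upper bounds converging to $E_R^\infty$, so the difficulty lies in the lower bounds. Computable lower bounds are known [Pi09]. Regularized relative entropies can also be approximated for families of states with suitably multiplicative polar sets [FFF24], a property that the separable states lack. To our knowledge, the previous negative results for $E_R^\infty$ are complexity-theoretic [HM13, Hu14], and so are compatible with computability. Wolf, Cubitt, and Pérez-García [WCP11] raised the question of undecidability for asymptotic problems in quantum information, and recent preprints address it for channel capacities [BMZ26, QC26].

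Our main result is that the statements "$E_R^\infty(\rho)>t$" are not recursively enumerable, even for Bell-diagonal states. Thus no computable hierarchy of lower bounds converges to $E_R^\infty$. The local dimension is part of the input, and we do not settle the problem in a fixed dimension.

Our second result concerns the injective norm of tensors of order three. This norm is multiplicative for nonnegative tensors [ZCH10], but not in general [WH02, HW08]. We show that its regularization is uncomputable. We start from a nonnegative tensor that slightly rewards each independent random variable, and add phases that cancel only when variables in different copies are identified. Cancellation between conjugate copies is familiar from [HW08]. Our main technical contribution is a converse, uniform in the number of copies: such identifications are essentially the only way to collect the reward. We then encode the subgroup tests of Bowen, Chapman, Lubotzky, and Vidick [BCLV24, BCV25].

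## 2 Preliminaries

We write $H$ and $I(\cdot:\cdot)$ for Shannon entropy and mutual information. For a random variable $y$, $\iota(y)$ is minus the logarithm of the probability of its observed value. The restriction of a string $x$ to a set $T$ of positions is $x_T$. We put $\omega=e^{2\pi i/3}$.

Recall that $E_R(\rho)=\min_\sigma \operatorname{tr}\rho(\log_2\rho-\log_2\sigma)$, over separable $\sigma$. For $U=\mathbb F_3^r$, the *Bell basis* of $\mathbb C^U\otimes\mathbb C^U$ consists of
$$\Phi_{u,\zeta}=|U|^{-1/2}\sum_{s\in U}\omega^{\zeta\cdot s}|s,s+u\rangle,\qquad u,\zeta\in U.$$
A Bell-diagonal state is given to an algorithm as a list of rational weights. For a projector $\Pi$, let $h(\Pi)$ be its largest expectation in a product state, and let $h^\infty(\Pi)=\lim_k h(\Pi^{\otimes k})^{1/k}$. By supermultiplicativity, this limit is also the supremum.

We use the following known results.

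**Fact 1** [Wi16]. If two states of local dimension $d$ are at trace distance at most $\epsilon$, their values of $E_R^\infty$ differ by at most $\epsilon\log_2d+(1+\epsilon)h_2(\epsilon/(1+\epsilon))$, where $h_2$ is the binary entropy.

A *subgroup test* consists of a finite set $\Sigma$, a finite nonempty set $\mathcal W$ of nonempty words over $\Sigma\cup\Sigma^{-1}$, and a family $\mathcal D$ of subsets of $\mathcal W$. When the free group on $\Sigma$ acts on a finite nonempty set, a point *passes* if the set of words in $\mathcal W$ that fix it belongs to $\mathcal D$. (We have merged the finitely many challenges of [BCLV24] into one.)

**Fact 2** [BCLV24, BCV25]. From a Turing machine one can compute a subgroup test with the following properties. If the machine halts, every point of some finite action passes. Otherwise, there is $\mu>0$ such that at least a $\mu$ fraction of the points fail in every finite action.

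**Fact 3** [BLR93]. If $g:\mathbb F_2^r\to\mathbb F_2$ violates $g(y+y')=g(y)+g(y')$ with probability $\epsilon$ for uniform $y,y'$, then $g$ differs from a linear function on an $O(\epsilon)$ fraction of its inputs.

**Fact 4** [BNS92]. Let $y_1,y_2,y_3$ be independent. Suppose $|g_i|\le1$ and $g_i$ does not depend on $y_i$. Then $|\mathbb E\,\omega^{F}g_1g_2g_3|^8\le \mathbb E\,\omega^{\partial F}$. Here $\partial F$ is the alternating sum of $F(y_1,y_2,y_3)$ over the eight combinations of two independent copies of each $y_i$.

The next result lets us work with product vectors instead of relative entropies.

**Theorem 1.** For a nonzero Bell-diagonal projector $\Pi$,
$$-\log_2h^\infty(\Pi)=\inf_\rho E_R^\infty(\rho),$$
where $\rho$ ranges over the Bell-diagonal states supported on $\Pi$.

*Proof.* See Appendix A. ∎

## 3 Uncomputability

We first define the puzzle and its associated projector.

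A *signed hypergraph* $G$ has a finite vertex set and a finite list of *triangles*. A triangle is an ordered triple of distinct vertices, with a label and a sign $\pm1$. We write $kG$ for $k$ disjoint copies of $G$.

A *gluing* is a partition of some of the vertices, called *alive*, into classes, subject to the following condition:

> For every label and every ordered triple of distinct classes, the signs of the triangles with that label and with vertices in those classes, in that order, sum to $0$ modulo $3$.

The maximum number of classes in a gluing is $\operatorname{cl}(G)$. A gluing is *exact* if all vertices are alive and the condition also holds for triples with repeated classes.

A *web* for $G$ consists of:

- a space $V=\mathbb F_3^m$ of size $N$, and a number $0<\eta<\frac12$ with $(\frac12+\eta)m$ integral;
- a set $S\subseteq V$ and subspaces $L_u\le V$ for $u\in S$, all of size $N^{1/2+\eta}$;
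- a function $\xi_\lambda:S\times S\to V$ for each label $\lambda$.

A *flag* is an element $x=(s,u)$ of $X=V\times S$. Its three *views* are
$$a=s,\qquad b=s+u,\qquad c=(u,\,s+L_u).$$
Each view takes $N$ values, and any two views determine the flag. We use $v,w$ for arbitrary views. Views of strings of flags are taken coordinatewise.

Let $G$ have $n$ vertices. For $x\in X^n$, put
$$\zeta_j(u)=\sum_{\text{triangles }(j,j',j'')}\text{sign}\cdot\xi_{\text{label}}(u_{j'},u_{j''}),\qquad \chi(x)=\omega^{\sum_j\zeta_j(u)\cdot s_j}.$$
Define
$$\|G\|=\max_{\alpha,\beta,\gamma}\Big|\sum_{x\in X^n}\chi(x)\alpha(a)\beta(b)\gamma(c)\Big|,$$
where $\alpha,\beta,\gamma$ are unit vectors in $\ell_2$. This is the injective norm of a tensor whose $k$th tensor power has norm $\|kG\|$. Put $\operatorname{val}(G)=\sup_k\frac1k\log_N\|kG\|$.

Let $\Pi_G$ project onto the Bell states $\Phi_{u,\zeta}$ with $u\in S^n$ and $\zeta_j\in\zeta_j(u)+L_{u_j}^\perp$ for all $j$. Its range has an orthogonal basis with one vector $\sum_{x\text{ with view }c}\chi(x)|a,b\rangle$ for each $c$. These vectors have squared norm $N^{(1/2+\eta)n}$. Hence
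$$\log_N h^\infty(\Pi_G)=2\operatorname{val}(G)-(\tfrac12+\eta)n.\tag{1}$$

**Theorem 2.** The set of pairs $(\rho,t)$, with $\rho$ Bell-diagonal, $t$ rational, and $E_R^\infty(\rho)>t$, is not recursively enumerable.

*Proof.* Suppose that it is. By Fact 1, we can then enumerate the strict lower bounds on the infimum in Theorem 1, using finer and finer rational nets. By (1), we can enumerate the strict upper bounds on $\operatorname{val}(G)$ for any given web. We use this to recognize the non-halting machines.

Given a machine, compute the tiles of Lemma 2 (see below). Let $q$ be their number, and let $C$ be $q$ times their largest weight. (If there are no tiles, the machine does not halt.) Search for an integer $Q>q$ such that every disjoint union $G$ of $Q$ tiles has a web satisfying
$$\operatorname{val}(G)<\eta(\operatorname{wt}(G)-C).\tag{2}$$
There are finitely many such $G$ for each $Q$, so success of this search is recognizable.

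If the machine does not halt, Lemma 2 gives $\operatorname{cl}(kG)\le k(\operatorname{wt}(G)-c_0Q)$ for all $k$. Choose $Q$ with $c_0Q>C+1$. Theorem 3 (Section 4), with $\epsilon=1$, provides a web satisfying (2).

If the machine halts, let $p_i$ be the frequency of tile $i$ in the exactly glued union from Lemma 2. For any $Q>q$, choose a union $G$ of $Q$ tiles containing at least $(Q-q)p_i$ copies of each tile $i$. For a suitable $k$, all but $kq$ tiles of $kG$ form copies of the exactly glued union. Lemma 1 gives $\operatorname{val}(G)\ge\eta(\operatorname{wt}(G)-C)$ for every web, so the search never succeeds.

Thus non-halting is recognizable, a contradiction. ∎

**Corollary 1.** No algorithm approximates any of the following to within a fixed additive constant:

1. $E_R^\infty$, on Bell-diagonal states;
2. the regularized geometric measure $\lim_k-\frac2k\log_2\|\psi^{\otimes k}\|_{\mathrm{inj}}$, on tripartite pure states with algebraic entries;
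3. the regularized minimum output min-entropy, on multi-qutrit Pauli channels with rational weights.

*Proof.* Each quantity is multiplied by $k$ under a $k$th tensor power. A constant-error algorithm would therefore give arbitrary precision. For item 1, this contradicts Theorem 2. Apply item 2 to the normalized tensor of $G$, and item 3 to the channel whose Choi state is proportional to $\Pi_G$. Each determines $\operatorname{val}(G)$, which the preceding proof shows to be uncomputable. ∎

**Corollary 2.** There is no computable function $k(d)$ such that $E_R(\rho^{\otimes k(d)})/k(d)\le E_R^\infty(\rho)+1$ for all states of local dimension $d$.

We now prove the two lemmata used above.

**Lemma 1.** If a union of connected components of $G$ has an exact gluing with $t$ classes, then $\|G\|\ge N^{\eta t}$ for every web.

*Proof.* Fix the flags on the other components. Take $\alpha,\beta,\gamma$ uniform on the view strings that are constant on each class. The phase is constant on the $|X|^t$ contributing strings. The sum therefore has modulus $|X|^tN^{-3t/2}=N^{\eta t}$. ∎

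**Lemma 2.** From a Turing machine one can compute finitely many signed hypergraphs, called *tiles*, with nonnegative rational weights, such that the following hold. (The weight $\operatorname{wt}$ of a disjoint union is the sum of the weights.)

1. If the machine halts, some nonempty disjoint union $G$ of tiles has an exact gluing with $\operatorname{wt}(G)$ classes.
2. Otherwise, there is $c_0>0$ such that $\operatorname{cl}(G)\le\operatorname{wt}(G)-c_0Q$ for every disjoint union $G$ of $Q$ tiles.

*Proof.* Take the test from Fact 2. Put $B=\sum_{w\in\mathcal W}|w|^2$ and $M=6B+8$. A tile will represent a point of an action.

A tile is specified by marks $e(w,i)\in\{0,1,2,3\}$, for $w\in\mathcal W$ and $0\le i\le|w|$, such that:

- for each $w$, the marks $e(w,0)$ and $e(w,|w|)$ are either both zero, or distinct and nonzero;
- the set $\{w:e(w,0)=0\}$ belongs to $\mathcal D$.

The tile has a *terminal* vertex $(w,i)$ for each zero mark, where $(w,|w|)$ and $(w,0)$ denote the same vertex.

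For each letter $\sigma\in\Sigma\cup\Sigma^{-1}$, the tile has a *port* with $M$ numbered *private* vertices. The port also has a slot for every occurrence $w_i\in\{\sigma,\sigma^{-1}\}$. This slot refers to $(w,i-1)$ if $w_i=\sigma$, and to $(w,i)$ otherwise. A slot with mark zero contains the corresponding terminal. The *color* of the port consists of $\{\sigma,\sigma^{-1}\}$ and the marks of its slots.

The port carries one triangle, in a fixed order, for each triple of occupied positions that includes at most one slot. Its label consists of the color and the three positions. Its sign is $+1$ if $\sigma\in\Sigma$, and $-1$ otherwise. Each private vertex contributes $1/2$ to the weight of the tile, and each terminal $(w,i)$ contributes $1/|w|$.

Suppose that every point of a finite action passes. For each $w$, mark its fixed points by $0$, and properly color its other cycles by $1,2,3$. Give the tile of a point $p$ the marks
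$$e(w,i)=\text{the }w\text{-mark of }p(w_1\cdots w_i)^{-1}.$$
Identify port $\sigma$ of $p$ with port $\sigma^{-1}$ of $p\sigma$, position by position. All triangles cancel. Private classes have size $2$, and terminal classes for $w$ have size $|w|$. This proves item 1.

For item 2, consider any gluing. Give an alive vertex the *share* $1/(\text{size of its class})$, and give other vertices share zero. The shares sum to the number of classes.

Suppose the private vertices of a port meet at least three classes. Each alive one then lies in a triangle on three distinct classes, and another port must carry a triangle with the same label on the same classes. So each alive private vertex is glued to its counterpart in another port.

Call a port *matched* if its private vertices meet three classes of size $2$. Take two of these private vertices and any other alive vertex of the port. Their triangle has exactly one possible companion, which must have the opposite sign. Hence there is a unique port of the same color and opposite sign such that every alive vertex is glued to its counterpart there. That port is matched to the first one.

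The private shares of a matched port sum to at most $M/2$. Those of an unmatched port sum to at most
$$1+(M-2)/3=M/2-(B+1).$$
This bound also covers ports whose private vertices meet at most two classes.

The matching defines a partial permutation of the tiles for each generator. Extend these to permutations. Let $y$ be the number of unmatched ports. From each tile and each position $(w,i)$, follow one full cyclic reading of $w$. At most $By$ of these paths leave a tile through an unmatched port.

If an alive terminal starts any other path, its class contains a terminal at every position of $w$. Its share is therefore at most $1/|w|$, and equality forces the path to return to its starting tile. Let $z$ count the terminals that start such paths and have share less than $1/|w|$. Each loses at least $1/(2B)$. The number of classes is thus at most
$$\operatorname{wt}(G)-(B+1)y+By-\frac z{2B}.$$

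Apart from at most $By+z$ tiles, a word $w$ fixes a tile exactly when $e(w,0)=0$. Indeed, if the mark is zero, the path returns by the preceding argument. If it is nonzero, a return through matched ports would give $e(w,|w|)=e(w,0)$, which is forbidden. These tiles pass the test, so $By+z\ge\mu Q$. We may take $c_0=\mu/(2B)$. ∎

## 4 Soundness

In this section, we show that arbitrary vectors do essentially no better than gluings.

From here on, except in Appendix A, logarithms and entropies have base $N$. We let $\eta\to0$, put $\theta=\eta^2$, and take $N$ sufficiently large in terms of $\eta$ and $G$. For a random flag or string of flags, define
$$\Delta(x)=\tfrac12\big(H(a)+H(b)+H(c)\big)-H(x).$$
Conditional versions use conditional entropies. Values of two different views are *neighbors* if they belong to a common flag.

**Lemma 3.** There are webs with the following properties as $\eta\to0$.

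- **(W1)** Two distinct values of one view have at most $N^{3\eta}$ common neighbors in any other view.
- **(W2)** There is $\delta=o(1)$, with $\delta\ge\sqrt\eta$, such that $\Delta(x)\ge-\eta H(v)-\eta\delta$ for every random flag and every view $v$.
- **(W3)** If a random flag has $\Delta(x)=o(1)$, then $\min\{\frac32-\iota(x),\iota(a),\iota(b),\iota(c)\}\le o(1)$ with probability $1-o(1)$.
- **(W4)** If random flags satisfy $H(x),H(x')\ge\frac32-o(1)$ and $H(v'|v)=o(1)$ for all three views, then $\Pr[u\ne u']=o(1)$.
- **(W5)** Let $\Xi(u,u')=\sum_\lambda\big(e_\lambda\xi_\lambda(u,u')+e'_\lambda\xi_\lambda(u',u)\big)$, with coefficients in $\mathbb F_3$ not all zero. For independent uniform $u_0,\dots,u_4\in S$,
$$\Pr\big[\Xi(u_1,u_3)-\Xi(u_1,u_4)-\Xi(u_2,u_3)+\Xi(u_2,u_4)\in L_{u_0}^\perp\big]\le N^{-1/3}.$$

*Proof.* See Appendix B. ∎

For a random $x\in X^J$ and $T\subseteq J$, the chain rule gives
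$$\Delta(x)=\Delta(x_T)+\Delta(x_{J\setminus T}|x_T)+\tfrac12\sum_v I(v:x_T|v_T).\tag{3}$$
Applying (W2) one coordinate at a time, we get
$$\Delta(x)\ge-\eta H(v)-\eta\delta|J|.\tag{4}$$
Consequently, vectors of norm at most one satisfy
$$\sum_{x\in X^J}|\alpha(a)\beta(b)\gamma(c)|\le|\operatorname{supp}\alpha|^{\eta}N^{\eta\delta|J|},\tag{5}$$
and likewise with the support of $\beta$ or $\gamma$. To see this, draw $x$ proportionally to the summand. By nonnegativity of relative entropy, the logarithm of the sum is at most $-\Delta(x)$.

**Theorem 3.** For every signed hypergraph $G$ and every $\epsilon>0$, there is a web such that
$$\log_N\|kG\|\le\eta\big(\operatorname{cl}(kG)+\epsilon k\big)\qquad\text{for all }k\ge1.$$

*Proof.* Fix $\kappa>0$ and use the webs of Lemma 3. Let $k$ depend arbitrarily on $\eta$, and let $n$ be the number of vertices of $kG$. We call these vertices *sites*. It suffices to prove
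$$\log\|kG\|\le\eta\big(\operatorname{cl}(kG)+2\kappa n+o(n)\big).\tag{6}$$

We write $\approx$ and $\lesssim$ for equality and inequality up to $o(n)$, meaning an error whose ratio to $n$ tends to zero with $\eta$. For sets of sites, $\approx$ refers to the size of the symmetric difference. Note that $\log 2^{O(n)}\approx0$.

The proof has three steps. We remove the sites of low entropy, restrict the sum to strings that repeat their flags, and then examine the phases.

*Step 1: removing sites.* This step is in the spirit of density restoration [GPW17]. For a set $K$ of sites, let $\Lambda(K)$ be the largest injective norm obtained by fixing the flags on $K$. Always $\Lambda(K)\ge1$. Choose $K$ to maximize $\Lambda(K)N^{2\kappa\eta|K|}$, and put $\Lambda=\Lambda(K)$. Then
$$\|kG\|\le\Lambda N^{2\kappa\eta n}.\tag{7}$$
Fix optimal flags on $K$ and optimal vectors $\alpha,\beta,\gamma$ on the remaining set $J$.

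The squared moduli of these vectors are distributions $P_a,P_b,P_c$. For a view string $v$, define its *profile*
$$f_v(T)=-\log P_v(v_T),\qquad T\subseteq J,$$
using the marginal of $P_v$ on $T$. Call $v$ *thin* if $f_v(T)\le\kappa|T|$ for some $T$ with $|T|\ge\sqrt\delta\,n$.

Split each vector into its non-thin part and at most $2^n$ thin parts, according to the first witness $T$. A thin part has at most $N^{\kappa|T|}$ restrictions to $T$. For fixed $x_T$, its contribution is at most $\Lambda(K\cup T)$ times the product of the norms of the three slices. Summing over $x_T$ with (5), its total contribution is at most
$$\Lambda(K\cup T)N^{\kappa\eta|T|+\eta\delta n}\le\Lambda N^{-\eta n(\kappa\sqrt\delta-\delta)}.$$
Discarding all thin parts therefore changes the sum by $o(\Lambda)$. By (5), we may also discard view strings of probability below $N^{-5n}$.

Divide the remaining strings into dyadic probability ranges and keep the best triple of ranges. We obtain numbers $h_a,h_b,h_c$ and restricted vectors, still called $\alpha,\beta,\gamma$, supported on non-thin strings with
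$$\tfrac12N^{-h_v}<P_v(v)\le N^{-h_v}.$$
Their sum has modulus at least $\Lambda N^{-\theta n}$. The profiles continue to refer to the original $P_v$. By (5),
$$\log\Lambda\le\eta(h_a+o(n)).$$
In view of (7), it remains to show that $h_a\lesssim\operatorname{cl}(kG)$.

Let $Z\subseteq X^J$ consist of the strings whose three views lie in the restricted supports. Put $h_*=(h_a+h_b+h_c)/2$. Each summand has modulus at most $N^{-h_*}$, so $\log|Z|\gtrsim h_*$. Inequality (4) gives the reverse bound.

Call a subset of $Z$ *heavy* if its size is $N^{h_*-o(n)}$. Call a random element of $Z$ *tight* if $H(x)\approx h_*$. In particular, a uniform element of a heavy set is tight.

*Step 2: selecting a pattern.* A *pattern* is a partition of $J$ into blocks, together with shifts $t_j\in V$. A string $x$ *follows* the pattern if $(s_j-t_j,u_j)$ is constant on every block. A string $a$ follows it if $a_j-t_j$ is constant on every block, and similarly for $b$. By Lemma 5 (see below), every heavy set has a heavy subset following a pattern with at most $h_a+o(n)$ blocks.

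Fix $\epsilon'>0$. Repeatedly remove from $\operatorname{supp}\alpha$ a piece of at least $N^{h_a-\epsilon'n}$ strings that follow one pattern with at most $h_a+\epsilon'n$ blocks. There are at most $2N^{\epsilon'n}$ pieces.

The elements of $Z$ whose $a$-view is left over cannot form a heavy set along any subsequence. Otherwise Lemma 5 would supply another piece, since a heavy set has $N^{h_a-o(n)}$ distinct $a$-views by Lemma 4(a). Their contribution is therefore $N^{-\Omega(n)}$, which is negligible. Letting $\epsilon'$ tend to zero slowly, we find a piece whose contribution has modulus at least $N^{-o(n)}$. Its pattern has $h_a+o(n)$ blocks, the lower bound coming from the size of the piece.

Split $\beta$ according to the set of blocks on which $b$ fails to follow this pattern, and keep the best part. Let $U$ be the union of these blocks. The contributing strings still form a heavy set. On each block in $U$, the common shifted $a$-value is a common neighbor of two distinct shifted $b$-values. By (W1), a uniform contributing string has $H(x_U|b)\approx0$. Lemma 4(a,b) now gives $|U|\approx0$.

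Fix the best value of $x_U$, losing a factor of at most $N^{2|U|}$. On the remaining $r\approx h_a$ blocks, $x$ follows the pattern. It is thus specified by one flag $y_i$ per block. Lemma 4 gives $h_*\approx3h_a/2$, so $|X|^rN^{-h_*}=N^{o(n)}$. Hence
$$\big|\mathbb E_{y\in X^r}\,\chi\,g_a g_b g_c\big|\ge N^{-o(n)},\tag{8}$$
where $|g_v|\le1$ and $g_v$ depends only on view $v$ of $y$.

*Step 3: cancellation.* Call three distinct blocks *unbalanced* if some ordering of them and some label violate the gluing condition. Take a maximal family of $\ell$ disjoint unbalanced triples. We show that $\ell\approx0$.

Suppose $\ell>0$, and let $t=O(n)$ be the number of triangles, so $\ell\le t$. Keep each triple with probability $\ell/(6t)$. Then delete one triple from each kept pair that a common triangle meets. For some outcome, at least $\ell'=\ell^2/(12t)$ triples remain, and no triangle meets two of them.

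Write the flags of each remaining triple as $y_1,y_2,y_3$, in an order witnessing the violation. Condition on $c(y_1)$, $a(y_2)$, $b(y_3)$ for each triple, and on all other flags. The first, second, and third flags form three independent groups. The functions $g_c,g_a,g_b$ do not depend on the first, second, and third group, respectively.

The $u$-coordinate of $y_1$ is now fixed. Therefore the only phase terms that depend on all three groups are
$$\Xi\big(u(y_2),u(y_3)\big)\cdot s(y_1),$$
one for each triple, with $\Xi$ as in (W5). The terms coming from the shifts do not depend on the first group.

Here $s(y_1)$ is uniform on a coset of $L_{u(y_1)}$, while $u(y_2)$ and $u(y_3)$ are uniform on $S$. Apply Fact 4 and average over the conditioning. Each triple contributes the probability in (W5), so the eighth power of the left side of (8) is at most $N^{-\ell'/3}$. Thus $\ell'\approx0$, and so $\ell\approx0$.

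Deleting the $3\ell$ blocks of the maximal family leaves a gluing with $h_a-o(n)$ classes. This proves (6). ∎

We finish the section with the two lemmata on tight variables, in the setting of Step 1.

Their estimates hold for arbitrary sequences of tight variables and sets, and hence uniformly. They also hold conditionally on any side information $W$ with $I(x:W)\approx0$, even for sets depending on $W$. Indeed, $H(x|W=W_0)\lesssim h_*$ for every value $W_0$, so all but an $o(1)$ fraction of the conditional distributions are tight. Whenever a set of sites is random, we condition on its value, which costs only $\log 2^n\approx0$.

**Lemma 4.** Let $x$ be tight, let $T\subseteq J$, and let $v$ be a view.

- **(a)** $H(v_T)\approx\mathbb E f_v(T)\gtrsim\kappa|T|$. In particular, $H(v)\approx h_v$.
- **(b)** $H(v_T)\approx\frac23H(x_T)$ and $I(v:x_T|v_T)\approx0$.
- **(c)** If $x'$ is a conditionally independent copy of $x$ given $a$, then $I(b:b')\approx0$.
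- **(d)** There is a random set $E\supseteq T$ with $H(x_E)\approx H(x_T)$ and $H(x_E)+H(x_{J\setminus E})\approx H(x)$.

*Proof.* We have $H(v)\lesssim h_v$, $H(x)\approx h_*$, and $\Delta(x)\gtrsim0$. Therefore $H(v)\approx h_v$ and $\Delta(x)\approx0$. The relative entropy of the law of $v$ from $P_v$ is then $o(n)$, and the same holds for its marginals. Since $v$ is not thin, (a) follows.

Every term in (3) is at least $-o(n)$. Hence
$$\Delta(x_T)\approx0,\qquad I(v:x_T|v_T)\approx0.\tag{9}$$

We next use conditional copies, as in [ZY98]. Let $T\subseteq U\subseteq J$ and $v\ne w$. Draw a conditionally independent copy $x'_U$ of $x_U$ given $(v_U,x_T)$, and let $E=\{j\in U:x_j=x'_j\}$. Then
$$H(x_E|v_U,x_T)\approx0,\tag{10}$$
because this entropy is bounded by the conditional mutual information of the copies given $E$, which is at most $H(E)$.

For $j\in U\setminus E$, we have $w_j\ne w'_j$, and $v_j$ is a common neighbor of these values. By (W1),
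$$\begin{aligned}H(x_U)+H(x_U|v_U,x_T)&\lesssim H(w_U,w'_U)+H(x_E|x_{U\setminus E},w_U)\\&\lesssim H(w_U)+H(w_U|w_T)+H(x_E|x_{U\setminus E},w_U).\end{aligned}\tag{11}$$

We claim that $H(x_U|v_U)\approx0$ implies $|U|\approx0$. The argument is symmetric in the views, so take $v=a$. By (9), $H(b_U)+H(c_U)\approx H(x_U)$, which means $I(b_U:c_U)\approx0$. Apply (10) with $T=\emptyset$ and $(v,w)=(b,c)$. It gives $H(c_E|b_U)\approx0$, so $H(c_E)\approx0$, and $\mathbb E|E|\approx0$ by (a). Now (11) reads
$$H(b_U)+2H(c_U)\lesssim2H(c_U).$$
Thus $|U|\approx0$, by (a).

For arbitrary $U,v,w$, take $T=\emptyset$ again. By (9), (10), and the claim, $\mathbb E|E|\approx0$. Hence (11) gives $2H(x_U)\lesssim H(v_U)+2H(w_U)$. Together with $\Delta(x_U)\approx0$, these inequalities force the three view entropies to agree up to $o(n)$. This proves (b). The first line of (11), with $U=J$, now gives $H(b,b')\gtrsim\frac43H(x)\approx2H(b)$. This proves (c).

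For (d), take $U=J$ and the given $T$. By (b), for every set $R$ and every view $v$,
$$H(x|v,x_R)\approx\tfrac13H(x|x_R).$$
Thus (10) implies $H(x_E)\approx H(x_T)$. Substitution in (11) gives
$$H(x)+\tfrac13H(x|x_T)\lesssim\tfrac23H(x)+\tfrac23H(x|x_T)+\tfrac13H(x|x_{J\setminus E}).$$
Equivalently, $H(x_T)+H(x_{J\setminus E})\lesssim H(x)$. Subadditivity completes the proof. ∎

**Lemma 5.** Every heavy set has a heavy subset that follows a pattern with at most $h_a+o(n)$ blocks.

*Proof.* See Appendix C. ∎

## Appendix A. The proof of Theorem 1

Logarithms in this appendix have base $2$. If $\rho$ is supported on $\Pi$, data processing gives $E_R(\rho^{\otimes k})\ge-\log h(\Pi^{\otimes k})$. This proves one inequality.

For the other, take an optimal product state for $\Pi^{\otimes k}$. Random local Pauli operations dephase it in the Bell basis and preserve separability. We may therefore regard it as a distribution on strings of $k$ Bell labels. Let $d$ be the number of labels. Some empirical distribution $\tau$ supported on $\Pi$ has probability
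$$p\ge h(\Pi^{\otimes k})/(k+1)^d.$$

Take $r$ copies of this separable state and append $t=\lceil\epsilon kr\rceil$ maximally mixed systems. Randomly permute all $n=kr+t$ systems. The result is separable. Every string containing $kr$ positions with empirical distribution $\tau$ has probability at least
$$\binom nt^{-1}d^{-t}\,p^r\,2^{-krH(\tau)}.$$
For fixed $\epsilon>0$, these strings have probability $1-o(1)$ under $\tau^{\otimes n}$ as $r\to\infty$.

Mix our state equally with the maximally mixed state. The other strings then contribute $o(n)$ to the relative entropy. Letting $r\to\infty$ and then $\epsilon\to0$ gives $E_R^\infty(\tau)\le-\frac1k\log p$. Finally, let $k\to\infty$. ∎

## Appendix B. Random webs

We prove Lemma 3. Choose $S$, the subspaces $L_u$, and the functions $\xi_\lambda$ uniformly and independently.

**Properties (W1) and (W5).** For a fixed $t\ne0$, the number of $u$ with $u,u+t\in S$ and the number of $u\in S$ with $t\in L_u$ both have mean at most $N^{2\eta}$. A union bound over families of $N^{3\eta}/3$ disjoint occurrences shows that either count exceeds $N^{3\eta}$ with superpolynomially small probability. Also, $|L_u\cap L_{u'}|>N^{3\eta}$ has probability $3^{-\Omega(\eta^2m^2)}$ for $u\ne u'$. These three bounds give (W1) with high probability.

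In (W5), the alternating sum is uniform over the choice of the $\xi_\lambda$ whenever $u_1,\dots,u_4$ are distinct. The expected probability is therefore at most $7N^{-1/2}$. There are boundedly many coefficient vectors, so Markov's inequality gives (W5) with high probability.

**Rich directions.** For $e=1$, a *direction* in $V^e$ is one of the $L_u$. For $e=2$, it is a product $L_u\times L_{u'}$ with $u\ne u'$. Directions are *disjoint* if they share no index $u$.

A set $\Gamma\subseteq V^e$ has *complexity* at most $D$ if it is the intersection of two unions of affine subspaces, using at most $D$ subspaces altogether. Every $\Gamma$ has complexity at most $|\Gamma|+1$. A direction is *rich* for $\Gamma$ if one of its cosets contains at least
$$M=N^\theta\max\{1,|\Gamma|N^{-e(1/2-\eta)}\}$$
points of $\Gamma$ that are pairwise distinct in each of the $e$ coordinates.

With high probability, the web has the following property.

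> **(R)** A set of complexity at most $D$ has fewer than $N^\theta D$ pairwise disjoint rich directions.

To prove it, fix $\Gamma$ and put $r=\lceil5/\theta\rceil$. A rich coset contains at least $(M/2)^r$ ordered $r$-tuples that are affinely independent in each coordinate. Each such tuple lies in one coset with probability at most $N^{-e(r-1)(1/2-\eta)}$. A given direction is thus rich with probability at most $N(2N^{-\theta})^r\le N^{-3}$.

Disjoint directions are independent, and there are at most $N^2$ directions. So (R) fails for this $\Gamma$ with probability at most $N^{-N^\theta D}$. There are only $N^{O(mD)}$ sets of complexity at most $D$, and a union bound proves (R).

Fix a web satisfying (W1), (W5), and (R). To apply (R), we need to find sets of low complexity.

**Lemma 6.** Let $k\ge N^{\Omega(1)}$. Consider at most $k$ points and at most $k$ affine subspaces, called lines, in $V^e$. Suppose that any two lines meet in at most $N^{o(1)}$ elements of $V^e$, and that there are at least $k^{3/2}N^{-o(1)}$ incidences. Then there are:

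- a nonempty substructure of minimum degree at least $k^{1/2}N^{-o(1)}$;
- a set $\Gamma$ of complexity $O(k^{0.3})$ and size at most $k^{0.6}N^{o(1)}$, containing at least $k^{0.1}N^{-o(1)}$ points of the substructure on each of its lines.

*Proof.* Repeatedly deleting points and lines of small degree gives the substructure. Independently put each remaining line into a first list with probability $k^{-0.7}$, into a second list with the same probability, or into neither. Let $\Gamma$ be the intersection of the unions of the two lists. The complexity and size bounds hold with high probability.

Fix a line $\ell$. Assign each other line through a point of the substructure on $\ell$ to one such point, uniformly at random. There are at most $N^{o(1)}$ choices for each line. By the Chernoff bound, some assignment gives every such point at least $k^{1/2}N^{-o(1)}$ lines.

For this assignment, the events that a point has an assigned line in each list are independent. Each has probability at least $k^{-0.4}N^{-o(1)}$. Another Chernoff bound, and a union bound over $\ell$, finish the proof. ∎

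For a nonempty $Y\subseteq X$, write $p=\log|Y|$, $p_v=\log|v(Y)|$, and $d=\frac12\sum_vp_v-p$.

**Lemma 7.** For every view $v$, we have $d\ge-\eta p_v-o(\eta)$. Moreover, if $d\le o(1)$, then $\min\{\frac32-p,p_a,p_b,p_c\}\le o(1)$.

*Proof.* We begin with the second claim. Suppose that $d\le o(1)$ and that all $p_v$ are bounded away from zero. Count pairs of flags with a common view $v$, as in the Kővári–Sós–Turán bound. By (W1), for $v\ne w$,
$$p\le p_v+o(1)\quad\text{or}\quad2p\le p_v+2p_w+o(1).$$

If the first alternative holds for $a$, then $p=p_b+p_c+o(1)$. Applying the alternatives to $(b,c)$ gives $p_b=o(1)$ or $p_c=o(1)$, a contradiction. The same reasoning applies to the other views. So the second alternative always holds, and $p_v=\frac23p+o(1)$ for all $v$.

Apply Lemma 6 to the points $a(Y)$ and the cosets $c(Y)$, with $k=N^{p_a+o(1)}$. If $p_a$ is bounded away from $1$, every direction in the substructure is rich for $\Gamma$. But the lines through one point give $k^{1/2-o(1)}$ distinct directions, contradicting (R). Thus $p_v=1-o(1)$ for all $v$, and $p=\frac32-o(1)$.

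For the first claim, put $M'=|Y|/(2|c(Y)|)$. If $M'\le N^{2\theta}$, then $p\le p_c+O(\theta)$. Together with $p\le p_a+p_b$, this gives $d\ge-O(\theta)$.

Otherwise, keep the $c$-values carrying at least $M'$ flags. At least half of $Y$ remains, and it uses at least $|Y|/(2|b(Y)|)$ indices $u$. Sample $a(Y)$ at rate $N^{2\theta}/M'$. For some sample $\Gamma$, each retained coset contains at least $N^\theta$ sampled points, and
$$\log|\Gamma|\le p_a+p_c-p+O(\theta).$$

If $|\Gamma|\le N^{1/2-\eta}$, all retained directions are rich. Then (R) gives $p-p_b\le p_a+p_c-p+O(\theta)$, so again $d\ge-O(\theta)$.

If $|\Gamma|>N^{1/2-\eta}$, then
$$2d\ge\tfrac12-\eta-(p-p_b)-O(\theta).$$
Since $p-p_b\le\log|S|$, we get $d\ge-\eta-O(\theta)$. If also $d<0$, then $p_a,p_c\ge p-p_b\ge\frac12-o(1)$.

The same argument works with $a$ and $b$ exchanged. Hence, unless $d\ge-O(\theta)$, all three $p_v$ are at least $\frac12-o(1)$. The first part of the proof then makes them $1-o(1)$. In every case, $d\ge-\eta p_v-o(\eta)$. ∎

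**Properties (W2) and (W3).** Given a random flag, discard the outcomes with $\iota(x)>3$. Divide the rest into cells by rounding $\iota(x),\iota(a),\iota(b),\iota(c)$ to multiples of $\theta$. Discard the cells of probability below $N^{-\theta}$. The discarded probability is at most $N^{-\theta/2}$. Its contribution to all four entropies is $o(\eta)$, since the second moments of the $\iota$'s are bounded.

On a retained cell $Y$, we have $p\ge\iota(x)-O(\theta)$ and $p_v\le\iota(v)+O(\theta)$. Lemma 7 gives
$$\tfrac12\sum_w\iota(w)-\iota(x)\ge-\eta\,\iota(v)-o(\eta).$$
Averaging proves (W2).

If $\Delta(x)=o(1)$, the left side tends to zero in probability. On the corresponding cells, $d=o(1)$, and $p,p_v$ agree with $\iota(x),\iota(v)$ up to $o(1)$. The second claim of Lemma 7 proves (W3).

**Property (W4).** By (W2), all six view entropies are $1-o(1)$. Nearly maximal entropy forces $\iota$ to concentrate. Also, $\iota(v,v')-\iota(v)$ is nonnegative and has mean $o(1)$. Thus, with probability $1-o(1)$,
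$$\iota(x)=\tfrac32+o(1),\qquad\iota(v),\ \iota(v'),\ \iota(v,v')=1+o(1).$$

Suppose that $u\ne u'$ with probability bounded away from zero. Then at least $N^{3/2-o(1)}$ pairs $(x,x')$ satisfy $u\ne u'$ and these estimates. Among them, each value of $a$ is paired with at most $N^{o(1)}$ values of $a'$, and conversely. The same holds for $c,c'$. Split these two bipartite graphs into matchings. Keeping the best two matchings retains $N^{3/2-o(1)}$ pairs.

Regard $(a,a')$ as a point of $V^2$, and $(c,c')$ as a coset of $L_u\times L_{u'}$. Distinct cosets differ in both coordinates, so they meet in at most $N^{6\eta}$ points. Lemma 6 applies with $k=N$, and all directions of its substructure are rich.

Among the lines through one point, each index $u$ occurs at most once in each coordinate. These lines therefore include $N^{1/2-o(1)}$ disjoint directions. This contradicts (R) and completes the proof of Lemma 3. ∎

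## Appendix C. The proof of Lemma 5

We first obtain a partition from a single profile. We then show that one partition works on a heavy set, and that its blocks consist of shifted copies.

**Lemma 8.** Let $f$ be a monotone function on the subsets of $J$, with $f(\emptyset)=0$. Suppose that, uniformly in the sets:

- **(F1)** $\kappa|T|\lesssim f(T)\lesssim|T|$;
- **(F2)** $f(T\cup U)+f(T\cap U)\lesssim f(T)+f(U)$;
- **(F3)** each $T$ has a superset $\overline T$ with $f(\overline T)\approx f(T)$ and $f(\overline T)+f(J\setminus\overline T)\approx f(J)$.

Then there are $B\subseteq J$ and $\pi:J\to B$, equal to the identity on $B$, such that
$$f(\pi^{-1}T)\approx f(T),\qquad f(T)+f(B\setminus T)\approx f(J)\qquad(T\subseteq B).\tag{12}$$

*Proof.* Apply (F2) to $U,\overline T$, and then to $U\cup\overline T,J\setminus\overline T$. With (F3), this gives
$$f(U)\approx f(U\cap\overline T)+f(U\setminus\overline T).\tag{13}$$
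Using (F1), we conclude that
$$f(T\cup U)\approx f(T)\quad\Longleftrightarrow\quad|U\setminus\overline T|\approx0.\tag{14}$$

We claim that $\overline{T\cup T'}\approx\overline T\cup\overline{T'}$. By (F2), adding $\overline T\cup\overline{T'}$ to $T\cup T'$ changes $f$ by $o(n)$, so (14) gives one inclusion. For the other, let $U=\overline{T\cup T'}\setminus(\overline T\cup\overline{T'})$. Applying (13) for $T$ and for $T'$ gives
$$f(T\cup T'\cup U)\approx f(T\cup T')+f(U).$$
Hence $f(U)\approx0$, and so $|U|\approx0$.

Let $\epsilon n$ bound the errors in the hypotheses, with $0<\epsilon=o(1)$. Choose $B$ to maximize $f(B)-\sqrt\epsilon|B|$. Then $f(B)\approx f(J)$, so $\overline B\approx J$. For $T\subseteq B$, put $R=(\overline T\cap B)\setminus T$. Maximality and (F2) give
$$\sqrt\epsilon|R|\le f(B)-f(B\setminus R)\le f(T\cup R)-f(T)+\epsilon n\le2\epsilon n.$$
Thus $\overline T\cap B\approx T$.

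Now let $U=\overline T\cap\overline{B\setminus T}$. Adding $U$ to $B\setminus T$ increases $f$ by $o(n)$ according to (14), and by $f(U)+o(n)$ according to (13). So $|U|\approx0$. It follows that $T\mapsto\overline T$, on subsets of $B$, preserves all Boolean operations up to $o(n)$ sites.

The remainder is the long-code test [BGS98]. Apply Fact 3 to the function $T\mapsto1[j\in\overline T]$ for each site $j$. We obtain sets $B_j\subseteq B$ such that
$$\overline T\approx\{j:|B_j\cap T|\text{ is odd}\}$$
on average over $T$. Writing $T=R\mathbin\triangle(R\mathbin\triangle T)$ for a uniform $R$ shows that this holds for every $T$.

Since $\overline B\approx J$, only $o(n)$ of the $B_j$ are empty. A parity of at least two variables fails to preserve the intersection of two random sets with probability at least $1/4$. Hence all but $o(n)$ of the $B_j$ are singletons $\{\pi(j)\}$. Since $\overline T\cap B\approx T$, we also have $\pi(j)=j$ for all but $o(n)$ elements of $B$.

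Put all exceptional sites into $B$, and let $\pi$ fix them. Then (12) follows from (F1) and (F3). ∎

*Proof of Lemma 5.* Let $Y$ be heavy.

*Typical profiles.* For all but an $o(1)$ fraction of $Y$, we have $f_a\approx f_b$ on every set, and $f_b$ satisfies (F1) and (F2). Indeed, suppose a constant fraction violates one of these statements by $\epsilon n$, with $\epsilon>0$ fixed. There are $2^{O(n)}$ choices of witnessing sets and of the sign of the error, so a heavy subset has the same violation. Its uniform distribution contradicts Lemma 4(a,b) or the basic entropy inequalities.

The same is true for (F3). Otherwise, a heavy subset satisfying (F2) violates (F3) by $\epsilon n$ for one fixed $T$. Apply Lemma 4(d) to its uniform distribution. The quantities
$$f_b(E)-f_b(T),\qquad f_b(E)+f_b(J\setminus E)-f_b(J)$$
are at least $-o(n)$ pointwise and have expectation $o(n)$. Both are therefore $o(n)$ for some outcome, a contradiction. We discard the exceptional strings from $Y$.

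*A common partition.* For each $b$-view occurring in $Y$, choose $(B,\pi)$ by Lemma 8. Let $x$ be uniform on $Y$, and resample it given $a$ to obtain $x'$. Since $f_b\approx f_a\approx f_{b'}$, the pair chosen for $b'$ also satisfies (12) for $f_b$.

By Lemma 4(c), for some value of $b'$, the conditional law of $b$ has relative entropy $o(n)$ from its unconditional law. Its support thus has unconditional probability $N^{-o(n)}$. So one pair $(B,\pi)$ satisfies (12) throughout a heavy subset.

Let $x$ now be uniform on that subset. By Lemma 4, (12) holds for the entropy function of each view and of $x$. In particular,
$$\kappa|\pi^{-1}T|\lesssim|T|\qquad(T\subseteq B).\tag{15}$$

*Separating the blocks.* We condition on a small random set, as in correlation rounding [RT12]. Let $R_t$ contain each element of $B$ independently with probability $t$, and put $F_v(t)=\mathbb E H(v_{\pi^{-1}R_t})$.

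By submodularity, $F_v$ is concave. By (12), $F_v(t)+F_v(1-t)\approx F_v(1)$. Since $F_v(0)=0$, it follows that $F_v(t)\approx tH(v)$.

Let $t\to0$ slowly, and set $W=(R_t,x_{\pi^{-1}R_t})$. Then $H(W)\approx0$, and
$$\sum_{i\in B}H(v_{\pi^{-1}(i)}|W)\le F_v'(t)\le F_v(t)/t\lesssim H(v).\tag{16}$$
On the other hand, subadditivity gives
$$\sum_iH(v_i|W)\gtrsim H(v),\qquad\sum_iH(x_{\pi^{-1}(i)}|W)\gtrsim H(x).$$
Therefore
$$\sum_iH(v_{\pi^{-1}(i)}|v_i,W)\approx0,\qquad\sum_i\Delta(x_{\pi^{-1}(i)}|W)\approx0.$$

Now condition on the value of $W$. Below, "almost every site" allows an expected number $o(n)$ of exceptions. By (3) and (4), the value of $\Delta$ at a site is at most its value on the block plus $O(\eta)$ times the block size. By (15), any $o(n)$ blocks contain $o(n)$ sites. Markov's inequality therefore gives, for almost every site $j$,
$$\Delta(x_j)=o(1),\qquad H(v_j|v_{\pi(j)})=o(1)\quad\text{for all }v.$$

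*Identifying the copies.* By (W3), there is $\epsilon=o(1)$ such that almost every site has either $\iota(x_j)\ge\frac32-\epsilon$, or $\iota(v_j)\le\epsilon$ for some view $v$. Let $E_v$ be the set of sites of the second kind. Given $W$ and $E_v$, each $v_j$ with $j\in E_v$ has at most $N^\epsilon$ possible values. Lemma 4(a) gives $\mathbb E|E_v|\approx0$.

Hence almost every site has conditional entropy $\frac32-o(1)$, and by (W2) its views have conditional entropy $1-o(1)$. Inequality (16) now gives $|B|\lesssim h_a$. Moreover, (15) and (W4) give $u_j=u_{\pi(j)}$ for almost every site.

Pass to a heavy subset on which the exceptional sites form one fixed set of size $o(n)$. Make these sites singleton blocks. On the other sites, put
$$t_j=a_j-a_{\pi(j)}=b_j-b_{\pi(j)}.$$
The string $(t_j)$ is a function of $a$ and also a function of $b$. After resampling a uniform element of this subset given $a$, it is thus a common function of $b$ and $b'$. By Lemma 4(c), its entropy is $o(n)$. Fixing its most likely value leaves a heavy set that follows the required pattern. ∎

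## References

- [BCLV24] L. Bowen, M. Chapman, A. Lubotzky, T. Vidick. The Aldous–Lyons conjecture I: Subgroup tests. arXiv:2408.00110.
- [BCV25] L. Bowen, M. Chapman, T. Vidick. The Aldous–Lyons conjecture II: Undecidability. arXiv:2501.00173.
- [BGS98] M. Bellare, O. Goldreich, M. Sudan. Free bits, PCPs, and nonapproximability: towards tight results. *SIAM J. Comput.* 27, 1998.
- [BLR93] M. Blum, M. Luby, R. Rubinfeld. Self-testing/correcting with applications to numerical problems. *J. Comput. Syst. Sci.* 47, 1993.
- [BMZ26] A. Bhattacharyya, A. Mehta, Y. Zhao. On the undecidability of quantum channel capacities. arXiv:2601.22471.
- [BNS92] L. Babai, N. Nisan, M. Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. *J. Comput. Syst. Sci.* 45, 1992.
- [BP10] F. Brandão, M. Plenio. A generalization of quantum Stein's lemma. *Commun. Math. Phys.* 295, 2010.
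- [FFF24] K. Fang, H. Fawzi, O. Fawzi. Generalized quantum asymptotic equipartition. arXiv:2411.04035.
- [GPW17] M. Göös, T. Pitassi, T. Watson. Query-to-communication lifting for BPP. *FOCS*, 2017.
- [HM13] A. Harrow, A. Montanaro. Testing product states, quantum Merlin-Arthur games and tensor optimization. *J. ACM* 60, 2013.
- [Hu14] Y. Huang. Computing quantum discord is NP-complete. *New J. Phys.* 16, 2014.
- [HW08] P. Hayden, A. Winter. Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$. *Commun. Math. Phys.* 284, 2008.
- [HY24] M. Hayashi, H. Yamasaki. Generalized quantum Stein's lemma and second law of quantum resource theories. arXiv:2408.02722.
- [La24] L. Lami. A solution of the generalised quantum Stein's lemma. arXiv:2408.06410.
- [Pi09] M. Piani. Relative entropy of entanglement and restricted measurements. *Phys. Rev. Lett.* 103, 2009.
- [QC26] The uncomputability of quantum capacity. arXiv:2612.19998.
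- [RT12] P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. *SODA*, 2012.
- [VPRK97] V. Vedral, M. Plenio, M. Rippin, P. Knight. Quantifying entanglement. *Phys. Rev. Lett.* 78, 1997.
- [VW01] K. Vollbrecht, R. Werner. Entanglement measures under symmetry. *Phys. Rev. A* 64, 2001.
- [WCP11] M. Wolf, T. Cubitt, D. Pérez-García. Are problems in quantum information theory (un)decidable? arXiv:1111.5425.
- [WH02] R. Werner, A. Holevo. Counterexample to an additivity conjecture for output purity of quantum channels. *J. Math. Phys.* 43, 2002.
- [Wi16] A. Winter. Tight uniform continuity bounds for quantum entropies. *Commun. Math. Phys.* 347, 2016.
- [ZCH10] H. Zhu, L. Chen, M. Hayashi. Additivity and non-additivity of multipartite entanglement measures. *New J. Phys.* 12, 2010.
- [ZY98] Z. Zhang, R. Yeung. On characterization of entropy function via information inequalities. *IEEE Trans. Inf. Theory* 44, 1998.
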